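\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage{cite}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks[4]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}
\title{Classification of Radial Blow-up for the Planar Keller--Segel System without a Sign Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the finite-time singularities of radial solutions to the Keller--Segel system
\begin{equation*}
u_t-\Delta u=-\nabla\cdot(u\nabla v),\qquad -\Delta v=u,\qquad x\in\R^2,
\end{equation*}
for integrable initial data of arbitrary size and sign. A solution which blows up at time $T$ concentrates exactly one stationary state. Its scale $\lambda(t)$ either follows the stable law known for non-negative solutions, or satisfies
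\begin{equation*}
\lambda(t)\sim C(T-t)^{\frac\ell2}|\log(T-t)|^{-\frac{\ell}{2(\ell-1)}}
\end{equation*}
for an integer $\ell\geq2$. Thus the list of rates found by Collot, Ghoul, Masmoudi and Nguyen is complete in the radial class. In the stable case we obtain the blow-up law to all logarithmic orders. The expansion is universal up to scaling, and it confirms the correction derived formally by Dyachenko, Lushnikov and Vladimirova. We also show that, along any line of bounded data with a non-negative direction, the rates with $\ell\geq2$ occur only on a null set. The proofs combine an exact identity for the Laplace transform of the mass function with a maximum principle for its flux.

{\bf Keywords}: Chemotaxis, Keller--Segel model, type II blow-up, quantized rates, asymptotic expansion.
\end{abstract}

\section{Introduction}
We consider the Cauchy problem for the parabolic--elliptic Keller--Segel system
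\begin{equation}\label{KS}
\begin{cases}
u_t-\Delta u=-\nabla\cdot(u\nabla v),\qquad &x\in\R^2,\ t>0,\\
-\Delta v=u,&x\in\R^2,\ t>0,\\
u(x,0)=u_0(x),&x\in\R^2,
\end{cases}
\end{equation}
where the second equation means $\nabla v=-\frac1{2\pi}\frac{x}{|x|^2}*u$. In chemotaxis $u$ is a cell density and $v$ is the concentration of an attractant, but the problem is well posed for every real-valued $u_0\in L^1(\R^2)$. It is invariant under the scaling $u\mapsto k^2u(kx,k^2t)$ and has the stationary solutions
\begin{equation*}
U_\lambda(x)=\frac{8\lambda^2}{(\lambda^2+|x|^2)^2},\qquad \lambda>0,
\end{equation*}
all of mass $8\pi$.

A non-negative solution blows up at a finite time $T$ exactly when its mass exceeds $8\pi$ \cite{Wei}. The works of Herrero and Vel\'azquez \cite{HV,V02}, Rapha\"el and Schweyer \cite{RS}, and Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN} describe a stable mechanism, in which $u\approx U_{\lambda(t)}$ and
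\begin{equation}\label{stable}
\lambda(t)\sim 2e^{-1-\frac\gamma2}\sqrt{T-t}\;e^{-\sqrt{|\log(T-t)|/2}}.
\end{equation}
Here $\gamma$ is Euler's constant. Mizoguchi \cite{Miz} proved that every \emph{non-negative} radial solution which blows up does so in this way; see also \cite{BC}.

The problem of classifying all blow-up mechanisms of \eqref{KS} was posed by Vel\'azquez \cite{V06}. Without a sign condition the answer is richer, even in the radial class. For each integer $\ell\geq2$, \cite{CGMN} gives a radial sign-changing solution with
\begin{equation}\label{unstable}
\lambda(t)\sim C(T-t)^{\frac\ell2}|\log(T-t)|^{-\frac{\ell}{2(\ell-1)}},
\end{equation}
the proof being sketched there as an adaptation of the stable case. The possibility of further mechanisms for sign-changing or non-radial solutions is raised in \cite[Section 1.2]{CGMN2}. We show that for radial solutions there are none.

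A second question concerns the accuracy of \eqref{stable}. Dyachenko, Lushnikov and Vladimirova \cite{DLV} found that this law becomes quantitatively correct only for $\lambda$ of order $10^{-10000}$. They derived corrections by formal perturbation theory and matched them with simulations. To our knowledge, the rigorous results stop at the leading order. We obtain a complete asymptotic expansion.

For a radial solution with maximal existence time $T<\infty$, we write
\begin{equation*}
M(r,t)=\int_{|x|<r}u(x,t)\,dx,\qquad \tau=T-t,\qquad s=-\log\tau,
\end{equation*}
and let $\lambda(t)$ be the smallest $r$ with $M(r,t)=4\pi$. Our first result is the classification.

\begin{theorem}\label{TH1}
Let $u_0\in L^1(\R^2)$ be radial and suppose that $T<\infty$. Then $\lambda(t)$ is well defined for $t$ near $T$, and
\begin{equation*}
\lim_{r\to0}\lim_{t\to T}M(r,t)=8\pi,\qquad \lim_{t\to T}\lambda(t)^2\|u(\cdot,t)-U_{\lambda(t)}\|_{L^\infty(\R^2)}=0.
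\end{equation*}
There is an integer $\ell\geq1$, which we call the index of the solution, such that \eqref{stable} holds if $\ell=1$, while
\begin{equation}\label{rateell}
\lambda(t)=C\,\tau^{\frac\ell2}s^{-\frac{\ell}{2(\ell-1)}}\Big(1+O\Big(\frac{\log s}{s}\Big)\Big)
\end{equation}
with some $C>0$ if $\ell\geq2$. Moreover, $\ell$ is at most the number of sign changes of $M(\cdot,0)-8\pi$ on $(0,\infty)$.
\end{theorem}

In particular, non-negative solutions have index one. The next result is new for them as well.

\begin{theorem}\label{TH2}
There are universal constants $d_1,d_2,\dots$, with $d_1=-1-\frac{\pi^2}3-\zeta(3)$, which have the following property. Let $u$ have index one, and set
\begin{equation*}
W=\log\frac{4(T-t)}{\lambda(t)^2}-1-\gamma .
\end{equation*}
Then $W\to\infty$ as $t\to T$, and there is $s_*\in\R$ such that for every $m\geq1$,
\begin{equation}\label{expansion}
s=\frac{W^2}2-W+\Big(1+\frac{\pi^2}6\Big)\log W+s_*+\sum_{k=1}^m\frac{d_k}{W^k}+O(W^{-m-1}).
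\end{equation}
The same holds if $\lambda(t)^2$ is replaced by $8/\|u(\cdot,t)\|_{L^\infty}$ in the definition of $W$.
\end{theorem}

The constants $d_k$ are computed from the recursion \eqref{formal} below. Rescaling a solution shifts $s_*$, so that up to scaling all solutions of index one have the same law to all orders. Inverting \eqref{expansion} gives
\begin{equation}\label{explicit}
\lambda(t)=2e^{-1-\frac\gamma2}\sqrt\tau\,\exp\bigg(-\sqrt{\frac s2}+\frac{(1+\frac{\pi^2}6)\log\sqrt{2s}+s_*-\frac12}{2\sqrt{2s}}+O\Big(\frac1s\Big)\bigg).
\end{equation}
The coefficient $1+\pi^2/6$ is the one predicted in \cite{DLV}. Our last result says that higher indices are exceptional.

\begin{theorem}\label{TH3}
Let $u_0,\phi\in L^1(\R^2)\cap L^\infty(\R^2)$ be radial, with $\phi\geq0$ and $\phi\not\equiv0$. For almost every $\alpha\in\R$, the solution with initial datum $u_0+\alpha\phi$ is either global or of index one.
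\end{theorem}

The theorem of \cite{Miz} is proved by comparison with the special solution of \cite{CGMN}, whose construction rests on a spectral analysis around $U_\lambda$. Our proofs use neither. We treat $n=1-M/8\pi$ as a perturbation of the constant state $0$. The linearization at this state is the four-dimensional heat equation, and the concentrating stationary state acts on it as a point source. A Laplace transform turns this description into an exact system of ordinary differential equations.

Two difficulties have to be overcome. First, one must compare $n$ with a stationary state, at all scales below $\sqrt{T-t}$, before anything is known about the rate. We do this by means of an explicit supersolution for the flux of $n$ (Lemma \ref{lmpoint}). Second, one must exclude decay faster than every power of $T-t$. For this we count intersections with small analytic solutions that vanish to high order at the blow-up point (Lemma \ref{lmlower}).

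Several of our tools have precedents. Testing \eqref{KS} against a backward Gaussian is the idea behind \cite{Wei}. Intersection counting was used to determine type II rates in \cite{Miz07,Miz}, and our selection of a dominant mode is a version of the ODE lemma in \cite{MZ}. A nonlocal equation for the scale also appears in the gluing construction of \cite{BDDM}. Deducing genericity from a superlinear separation within a monotone family is an idea used in \cite{FRS}. Radial symmetry is essential throughout, and we do not address non-radial solutions.

Section 2 collects the basic facts about the mass function. Section 3 establishes its decay properties near the blow-up point, and Section 4 contains the proofs of the three theorems.

\section{Preliminaries}
We use the local theory in the form given in \cite[Theorem 3.1]{BC}; see also \cite{Wei}.

\begin{lemma}[Local well-posedness]\label{lmlocal}
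For $u_0\in L^1(\R^2)$, problem \eqref{KS} has a unique maximal mild solution $u\in C([0,T);L^1)$. It is smooth for $t>0$ and belongs to $C((0,T);W^{k,1}\cap W^{k,\infty})$ for all $k$. If $T<\infty$, then $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$.
\end{lemma}

From now on $u$ is radial and $T<\infty$. When studying the limit $t\to T$ we may restart at a positive time, so we assume that the above regularity holds up to $t=0$. Constants $c,C>0$ may depend on the solution. Set
\begin{equation*}
z=\frac{|x|^2}4,\qquad n(z,t)=1-\frac{M(2\sqrt z,t)}{8\pi},\qquad J=zn_z+n-n^2 .
\end{equation*}
Then $u=-2n_z$ and $|\nabla v|=4|1-n|/|x|$. Integrating \eqref{KS} over balls gives
\begin{equation}\label{neq}
n_t=J_z=(zn)_{zz}-(n^2)_z,\qquad n(0,t)=1,\qquad J(0,t)=0 .
\end{equation}
The state $U_\lambda$ corresponds to $n=p/(p+z)$ with $p=\lambda^2/4$, for which $J\equiv0$. With
\begin{equation*}
\cP=\partial_t-z\partial_z^2-2(1-n)\partial_z,\qquad \cQ=\partial_t-z\partial_z^2-(1-2n)\partial_z,
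\end{equation*}
we have $\cP n=0$ and $\cQ J=0$. If $\tilde n$ is another solution of the differential equation in \eqref{neq}, then $\cP(n-\tilde n)=-2\tilde n_z(n-\tilde n)$. Hence the comparison principle holds.

\begin{lemma}\label{lmbasic}
For $0\leq t<T$ we have
\begin{equation}\label{basic}
|n|\leq C,\qquad n_z\leq C,\qquad |u|\leq C(1+|x|^{-2}).
\end{equation}
The function $n$ extends smoothly to $(0,\infty)\times[0,T]$, and $n(\cdot,T)\not\equiv0$.
\end{lemma}
\begin{proof}
The $L^1$ norm of $u$ is non-increasing, by Kato's inequality. Since $u_t-\Delta u+\nabla v\cdot\nabla u=u^2\geq0$, the infimum of $u$ is non-decreasing. This gives the first two bounds. In the variable $r=|x|$ we have $n_t=n_{rr}+(3-4n)n_r/r$. Interior parabolic estimates yield $|n_r|\leq C(1+1/r)$, and hence the third bound, as well as the smooth extension.

We recall the backward uniqueness theorem of \cite{ESS}: if a bounded smooth function $w$ satisfies $|w_t-\Delta w|\leq C(|w|+|\nabla w|)$ in $\{|x|>R\}\times[0,T]$ and vanishes at $t=T$, then it vanishes identically there. It applies to $w=n(|x|^2/4,t)$ for every $R>0$. So $n(\cdot,T)\equiv0$ would contradict $n(0,t)=1$.
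\end{proof}

Next we recall the Sturmian properties \cite{Mat,Ang}. The degeneracy at $z=0$ plays no role, because $w$ does not vanish there.

\begin{lemma}\label{lmsturm}
Let $0<z_0\leq\infty$. Let $w$ be a bounded solution of $w_t=zw_{zz}+b_1w_z+b_0w$ in $(0,z_0)\times(t_0,t_1]$, continuous up to the boundary, where $b_0,b_1$ are smooth and bounded. Suppose that $w\neq0$ on $z=0$, and also on $z=z_0$ if $z_0<\infty$. Then the number of sign changes of $w(\cdot,t)$ is non-increasing on $[t_0,t_1]$. If $z_0<\infty$, then for all but countably many $t$ the zeros of $w(\cdot,t)$ are simple and finite in number.
\end{lemma}

The following identity is the basis of our computation of the rates.

\begin{lemma}\label{lmlaplace}
For $t<\min\{\theta,T\}$ let $H(\theta,t)=\int_0^\infty n(z,t)e^{-z/(\theta-t)}dz$. Then
\begin{equation}\label{laplace}
\partial_tH(\theta,t)=-\frac1{\theta-t}\int_0^\infty n^2e^{-z/(\theta-t)}\,dz .
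\end{equation}
In particular, $H(\theta,t)>0$ whenever $t<\theta\leq T$.
\end{lemma}
\begin{proof}
Put $\sigma=\theta-t$. Since $J=(zn)_z-n^2$ vanishes at $z=0$, two integrations by parts give
\begin{equation*}
\int_0^\infty n_te^{-z/\sigma}dz=\frac1{\sigma^2}\int_0^\infty zne^{-z/\sigma}dz-\frac1\sigma\int_0^\infty n^2e^{-z/\sigma}dz.
\end{equation*}
The first term on the right cancels with the time derivative of the kernel. The last assertion follows from \eqref{laplace} and $|H|\leq C(\theta-t)$.
\end{proof}

Finally, let $L_j$ and $L_j^{(1)}$ be the Laguerre polynomials, with $L_{-1}=0$. We need the following classical facts \cite{Sz}, valid for $y\geq0$ and $|\varepsilon|<1$:
\begin{gather}
\sum_{j\geq0}e^{-y}L_j(y)\varepsilon^j=\frac{e^{-y/(1-\varepsilon)}}{1-\varepsilon},\qquad L_j-L_{j-1}=-\frac yjL^{(1)}_{j-1}\quad(j\geq1),\label{lag1}\\
|L_j(y)|\leq e^{y/2},\qquad |e^{-y}L_j(y)-1|\leq C(1+j)\min\{y,1\}.\label{lag2}
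\end{gather}
The last bound follows from the preceding one, $L_j(0)=1$ and $L_j'=-\sum_{i<j}L_i$. The polynomial $L_k^{(1)}$ solves $yw''+(2-y)w'+kw=0$, is positive at $0$, and has $k$ simple positive zeros. These polynomials form an orthogonal basis of $L^2(ye^{-y}dy)$, with $\|L_k^{(1)}\|^2=k+1$.

\section{Decay Properties near the Blow-up Point}
In the self-similar variable $y=z/\tau$, the function $N(y,s)=n(z,t)$ solves
\begin{equation}\label{Neq}
N_s=yN_{yy}+(2-2N-y)N_y,\qquad s\geq s_0:=-\log T .
\end{equation}
In this section we show that $N$ tends to zero along a single Laguerre mode.

\subsection{Convergence to the constant state}

\begin{lemma}\label{lmmass}
For every $\delta>0$,
\begin{equation*}
\lim_{z_0\to0}\ \limsup_{t\to T}\ \sup_{\delta\tau\leq z\leq z_0}|n(z,t)|=0 .
\end{equation*}
\end{lemma}
\begin{proof}
By \eqref{basic}, $n-Cz$ is non-increasing in $z$, so $n_*=\lim_{z\to0}n(z,T)$ exists. The functions $n(\kappa z,T+\kappa t)$ solve the equation in \eqref{neq}. As $\kappa\to0$, they converge along subsequences, locally smoothly on $(0,\infty)\times(-\infty,0]$, to solutions $\bar n$ with $\bar n_z\leq0$ and $\bar n(\cdot,0)=n_*$. The function $w=-\bar n_z\geq0$ satisfies
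\begin{equation*}
w_t-zw_{zz}-(3-2\bar n)w_z=2w^2\geq0
\end{equation*}
and vanishes at $t=0$. The strong maximum principle gives $w\equiv0$, so $\bar n\equiv n_*$. Hence $N(y,s)\to n_*$ for each $y>0$. By the monotonicity of $n-Cz$, it only remains to prove that $n_*=0$.

By dominated convergence $H(T,t)/\tau\to n_*$, so $n_*\geq0$ by Lemma \ref{lmlaplace}. Suppose that $n_*>0$. Since $n(z,t)\geq n(z_0,t)-Cz_0$ for $z\leq z_0$, we have $n\geq n_*/2$ on some rectangle $[0,z_0]\times[t_0,T)$. For small $p>0$, the stationary solution $p/(p+z)$ lies below $n$ on the parabolic boundary of this rectangle, and therefore inside it. Together with \eqref{basic} this gives $|1-n|\leq C\min\{z,1\}$. Thus $\nabla v$ is bounded up to time $T$. Duhamel's formula and Gronwall's inequality then bound $u$, which contradicts Lemma \ref{lmlocal}.
\end{proof}

The convergence cannot be faster than a power of $\tau$.

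\begin{lemma}\label{lmlower}
There are an integer $K\geq1$ and a compact interval $I\subset(0,\infty)$ such that $\max_{y\in I}|N(y,s)|\geq ce^{-Ks}$ for all large $s$.
\end{lemma}
\begin{proof}
By Lemma \ref{lmbasic}, there are $z_0>0$ and $t_0<T$ with $n(z_0,t)\neq0$ for $t_0\leq t\leq T$. By Lemma \ref{lmsturm}, we may assume that $n(\cdot,t_0)$ has finitely many zeros in $[0,z_0]$, all simple. Let $K-1$ be their number.

We construct a solution $\tilde n=\sum a_{i,j}\tau^iz^j$ of the equation in \eqref{neq} with $\tilde n(0,t)=\varepsilon\tau^K$. Its coefficients must satisfy
\begin{equation}\label{series}
a_{i,0}=\varepsilon\delta_{iK},\qquad a_{i,j+1}=-\frac{(i+1)\,a_{i+1,j}}{(j+1)(j+2)}+\frac{(\tilde n^2)_{i,j+1}}{j+2},
\end{equation}
where $(\tilde n^2)_{i,j}$ are the coefficients of $\tilde n^2$. Let $\rho=4\max\{T,z_0\}$. We work in the Banach space of series with no terms of total degree less than $K$, with the norm
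\begin{equation*}
\|\tilde n\|=\sum_{i,j}|a_{i,j}|\,\rho^{i+j}\frac{i!\,j!}{(i+j)!}.
\end{equation*}
This norm is submultiplicative. The linear term in \eqref{series} has operator norm at most $\frac12$, and the quadratic term has norm at most $\frac12\|\tilde n\|^2$. For small $\varepsilon>0$, the contraction principle gives a solution with $\|\tilde n\|\leq4\varepsilon\rho^K$. The series converges for $|\tau|,|z|<\rho/2$, so $\tilde n=O(\varepsilon)$ in $C^1([0,z_0]\times[0,T])$. Its homogeneous part of degree $K$ solves $w_t=(zw)_{zz}$. Therefore
\begin{equation}\label{jet}
\tau^{-K}\tilde n(y\tau,t)\to\varepsilon L_K^{(1)}(y)/L_K^{(1)}(0)\qquad\text{as }t\to T.
\end{equation}

Fix $\varepsilon$ so small that $n-\tilde n$ does not vanish on $\{0,z_0\}\times[t_0,T)$ and has $K-1$ sign changes in $[0,z_0]$ at time $t_0$. By Lemma \ref{lmsturm}, it has at most $K-1$ sign changes at later times. Choose $0<y_0<\dots<y_K$ at which $L_K^{(1)}$ alternates in sign. For $t$ near $T$, we cannot have $|n|<|\tilde n|$ at all the points $z=y_i\tau$, since this would produce $K$ sign changes. The lemma now follows from \eqref{jet}, with $I=[y_0,y_K]$.
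\end{proof}

\subsection{Pointwise estimates}
Put $\mu=K+\frac12$. Let $\delta>0$ be small and $R>1$ be large, as specified in the next proof, with $I\subset[\delta/2,R]$. We measure the size of $N$ by
\begin{equation*}
A(s)=\max_{\delta/2\leq y\leq R}|N(y,s)|,\qquad a(s)=\sup_{s'\geq s_0}A(s')\,\omega(s-s'),
\end{equation*}
where $\omega(\sigma)=\min\{e^{-\mu\sigma},e^{\sigma/2}\}$. Since $\omega(\sigma+\sigma')\geq\omega(\sigma)\omega(\sigma')$, we have
\begin{equation}\label{env}
A\leq a,\qquad a(s-\sigma)\leq e^{\mu\sigma}a(s),\qquad a(s+\sigma)\leq e^{\sigma/2}a(s)\qquad(\sigma\geq0).
\end{equation}
By Lemmas \ref{lmmass} and \ref{lmlower},
\begin{equation}\label{alower}
a(s)\to0,\qquad a(s)\geq ce^{-Ks}.
\end{equation}
For $t$ near $T$, let $p(t)=\lambda(t)^2/4$ be the first point where $n(\cdot,t)=\frac12$, and set
\begin{equation*}
f(s)=p(t)/\tau .
\end{equation*}
Lemma \ref{lmmass} shows that $p$ is well defined and that $f\to0$.

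\begin{lemma}\label{lmpoint}
For large $s$ we have $f\leq Ca$ and
\begin{equation}\label{point}
\Big|N(y,s)-\frac{f}{f+y}\Big|\leq Ca(s)(1+y)^\mu\qquad\text{for all }y\geq0.
\end{equation}
Moreover, $|u-U_\lambda|\leq Ca(s)|x|^{-2}$ for $0<z\leq\delta\tau$.
\end{lemma}
\begin{proof}
Fix a large $s$ and put $a_*=a(s)e^{\mu s}$. By \eqref{env} and \eqref{alower}, $a_*\geq c$ and $a(s')\leq a_*e^{-\mu s'}$ for $s'\leq s$. In Steps 1 and 2 we apply the maximum principle for self-similar times $s'\leq s$.

\textbf{Step 1.} Let $C_1$ be an upper bound for $|\mu(\mu+1-2n)|$ and $|(\mu-1)(\mu-2n)|$, and take $R\geq4C_1$. In the region $z\geq R\tau$, the function $\varphi=z^\mu-2C_1\tau z^{\mu-1}$ satisfies $\frac12z^\mu\leq\varphi\leq z^\mu$ and
\begin{equation*}
\cP\varphi\geq z^{\mu-1}\big(2C_1-C_1-2C_1^2\tau/z\big)\geq0 .
\end{equation*}
We have $|n|\leq Ca_*\varphi$ on $z=R\tau$, at $t=0$, and for large $z$. Hence this holds in the whole region. Recalling the definition of $A$, we get
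\begin{equation}\label{outer}
|N(y,s)|\leq Ca(s)(1+y)^\mu\qquad\text{for }y\geq\delta/2 .
\end{equation}

\textbf{Step 2.} We claim that
\begin{equation}\label{flux}
|J|\leq Ca(s)\qquad\text{for }0\leq z\leq\delta\tau .
\end{equation}
Let $G=\int_0^z(2n-1)\,dz'$, so that $|G|\leq C_0z$ with $C_0=1+2\sup|n|$. Since $G_t=2J$,
\begin{equation*}
\cQ G=2J-2zn_z+(1-2n)^2=1-2n+2n^2\geq\tfrac12 .
\end{equation*}
Take $\delta\leq1/(6\mu C_0)$. In the region $z\leq\delta\tau$, the function $\psi=\tau^{\mu-1}(G+2C_0\delta\tau)$ satisfies
\begin{equation*}
C_0\delta\tau^\mu\leq\psi\leq3C_0\delta\tau^\mu,\qquad \cQ\psi\geq\tau^{\mu-1}\big(\tfrac12-3\mu C_0\delta\big)\geq0 .
\end{equation*}
Now $J=yN_y+N-N^2$. Regard \eqref{Neq} as a linear equation with bounded coefficients on $[\delta/2,2\delta]\times[s'-1,s']$. The interior gradient estimate gives $|J|\leq Ca(s')$ at $y=\delta$ for $s'\geq s_0+1$. Also, $J$ vanishes at $z=0$ and is bounded on $y\leq\delta$ at $s'=s_0+1$. Since $\cQ J=0$, we obtain $|J|\leq Ca_*\psi$, which proves \eqref{flux}.

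\textbf{Step 3.} Let $q=p/(p+z)$ and $w=n-q$. Then
\begin{equation}\label{riccati}
zw_z+(1-n-q)w=J,\qquad w(p)=0 .
\end{equation}
For $p\leq z\leq\delta\tau$ we have $n\leq\frac34$ by \eqref{basic}, so $1-n-q\geq\frac14-q$. For $z\leq p$ we have $n\geq\frac12$, so $1-n-q\leq-\frac12+(1-q)$. Note that
\begin{equation*}
\int_p^\infty q\,\frac{dz}z=\int_0^p(1-q)\frac{dz}z=\log2 .
\end{equation*}
Variation of constants, starting from $z=p$ in either direction, gives $|w|\leq8\sup_{[0,\delta\tau]}|J|\leq Ca$ on $[0,\delta\tau]$. At $z=\delta\tau$ this yields $f/(f+\delta)\leq Ca$, so $f\leq Ca$. Together with \eqref{outer}, we obtain \eqref{point}. The last assertion follows from \eqref{riccati}, because $u-U_\lambda=-2w_z$.
\end{proof}

\subsection{The dominant mode}
For $j\geq0$ define
\begin{equation*}
\beta_j(s)=\int_0^\infty N(L_j-L_{j-1})e^{-y}dy,\qquad \Pi_j(s)=\int_0^\infty N^2L_je^{-y}dy .
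\end{equation*}
These functions are bounded uniformly in $j$ and $s$. By \eqref{lag1}, $H(\theta,t)=\sum_j\beta_j\tau^{1-j}(T-\theta)^j$ for $|T-\theta|<\tau$, and the right side of \eqref{laplace} equals $-\sum_j\Pi_j\tau^{-j}(T-\theta)^j$. Comparing coefficients, we find the exact system
\begin{equation}\label{ode}
\beta_j'+(j-1)\beta_j=-\Pi_j,\qquad j\geq0 .
\end{equation}
By \eqref{lag1} we also have $N=-\sum_{j\geq1}\beta_jL^{(1)}_{j-1}$ in $L^2(ye^{-y}dy)$.

Write $\Lambda=\log(1/a)$. From \eqref{point}, \eqref{lag2}, $f\leq Ca$ and $\int_0^\infty f^2(f+y)^{-2}dy=f$, we get for large $s$, uniformly in $j$,
\begin{equation}\label{Pi}
|\Pi_j|\leq C(f+a^2),\qquad |\Pi_j-f|\leq C(1+j)a^2\Lambda .
\end{equation}
Next, $\sum_j\beta_j(1-\kappa)^j=\int_0^\infty Ne^{-y/\kappa}dy$ for $0<\kappa\leq1$. Insert \eqref{point} and use the expansion
\begin{equation*}
\int_0^\infty\frac{e^{-\xi y}}{1+y}\,dy=-\log\xi-\gamma+O(\xi|\log\xi|)\qquad\text{as }\xi\to0^+.
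\end{equation*}
This gives the matching relation
\begin{equation}\label{match}
\sum_{j\geq0}\beta_j(1-\kappa)^j=f\Big(\log\frac\kappa f-\gamma\Big)+O(a\kappa),\qquad\text{uniformly for }a^{1/4}\leq\kappa\leq1 .
\end{equation}

\begin{proposition}\label{propmode}
There is $\ell\in\{1,\dots,K+1\}$ such that $\beta:=\beta_\ell$ satisfies $ca\leq\beta\leq Ca$ for large $s$, and
\begin{equation}\label{profile}
N(\cdot,s)/\beta(s)\to-L^{(1)}_{\ell-1}\qquad\text{locally uniformly in }(0,\infty).
\end{equation}
With $\Gamma=\log(1/\beta)$, we have
\begin{equation}\label{law}
f=\frac\beta\Gamma\Big(1+O\Big(\frac{\log\Gamma}\Gamma\Big)\Big),\qquad \Gamma'=\ell-1+\frac1\Gamma+O\Big(\frac{\log\Gamma}{\Gamma^2}\Big).
\end{equation}
\end{proposition}
\begin{proof}
\textbf{Step 1.} We first show that the right side of \eqref{ode} is $o(a)$. Since $\beta_0$ is bounded,
\begin{equation}\label{beta0}
\beta_0(s)=\int_0^\infty e^{-\sigma}\Pi_0(s+\sigma)\,d\sigma .
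\end{equation}
Thus $\beta_0=O(a)$ by \eqref{Pi} and \eqref{env}. Taking $\kappa=1$ in \eqref{match} gives $f\log(1/f)\leq Ca$. As $f\leq Ca$, it follows that
\begin{equation}\label{fsmall}
f+\sup_j|\Pi_j|\leq Cb,\qquad\text{where }b=a/\Lambda .
\end{equation}
Fix $s_1$ such that this holds and $\Lambda\geq1$ for $s\geq s_1$. By \eqref{env}, $\Lambda$ is Lipschitz continuous. So, on $[s_1,\infty)$, the function $b$ satisfies the last two inequalities of \eqref{env} with an extra factor $C(1+\sigma)$. For $j\geq K+2$ we have $j-1\geq\mu+\frac12$, and \eqref{ode} gives
\begin{equation*}
|\beta_j(s)|\leq Ce^{-(j-1)(s-s_1)}+Cb(s)\int_0^\infty(1+\sigma)e^{-(j-1-\mu)\sigma}d\sigma .
\end{equation*}
Using \eqref{alower} and \eqref{beta0}, we conclude that for $s\geq s_1+1$,
\begin{equation}\label{high}
|\beta_0|\leq Cb,\qquad |\beta_j|\leq Cb/j\quad\text{for all }j\geq K+2 .
\end{equation}

\textbf{Step 2.} Let $B=(\sum_{j=1}^{K+1}\beta_j^2)^{1/2}$. By \eqref{point} and $f\log(1/f)\leq Ca$, the function $N/a$ is bounded in $L^2(ye^{-y}dy)$. In particular $B\leq Ca$. By \eqref{high},
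\begin{equation}\label{low}
\frac1a\Big(N+\sum_{j=1}^{K+1}\beta_jL_{j-1}^{(1)}\Big)\to0
\end{equation}
weakly in this space. Interior estimates for \eqref{Neq}, with \eqref{point} and \eqref{env}, show that the functions $N(\cdot,s)/a(s)$ are locally equicontinuous in $(0,\infty)$. So \eqref{low} holds locally uniformly, and
\begin{equation}\label{AB}
A\leq CB+o(a).
\end{equation}

\textbf{Step 3.} We prove that $B\geq ca$ for large $s$. Let
\begin{equation*}
\bar B(s)=\sup_{s'\geq s_0}B(s')\,\omega(s-s').
\end{equation*}
The supremum defining $a(s)$ is attained at some $s'$. There $A(s')=a(s')$, because $a(s)\geq a(s')\omega(s-s')$. Moreover $s'\to\infty$ as $s\to\infty$, by \eqref{alower} and $\mu>K$. Hence \eqref{AB} gives $A(s')\leq CB(s')$, and so $a\leq C\bar B$ for large $s$.

For the same reasons, the supremum defining $\bar B(s)$ is attained at a point $s''$ such that $B(s'')=\bar B(s'')$ and $s''\to\infty$ as $s\to\infty$. At this point $B\geq ca$. Therefore \eqref{ode} and \eqref{fsmall} give
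\begin{equation*}
-K-o(1)\leq B'(s'')/B(s'')\leq o(1).
\end{equation*}
By maximality, this quotient equals $-\mu$ if $s''<s$, and $\frac12$ if $s''>s$. Both are impossible for large $s$. Thus $s''=s$, and $B(s)=\bar B(s)\geq ca(s)$.

\textbf{Step 4.} We now have $\beta_j'=(1-j)\beta_j+o(B)$ for $1\leq j\leq K+1$. Each ratio $\rho_k=B^{-2}\sum_{j=1}^k\beta_j^2$ then satisfies $\rho_k'\geq2\rho_k(1-\rho_k)-o(1)$, so it tends to $0$ or to $1$. Let $\ell$ be the first $k$ with $\rho_k\to1$. Then $|\beta_\ell|/B\to1$ and $\beta_\ell'/\beta_\ell\to1-\ell$, and \eqref{profile} follows from \eqref{low}.

The function $b$ is comparable to $|\beta_\ell|/\log(1/|\beta_\ell|)$, whose logarithmic derivative tends to $1-\ell$. Integrate \eqref{ode} forward if $\ell<j\leq K+1$. If $1\leq j<\ell$, integrate it from $+\infty$, which is possible since $e^{(j-1)s}\beta_j\to0$. In both cases we find $\beta_j=O(b)$.

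Finally, take $\kappa=1/\Lambda$ in \eqref{match}. By \eqref{high}, the terms with $j\geq K+2$ contribute $O(b\log\Lambda)$. Hence
\begin{equation*}
f\log\frac1f=\beta_\ell+O\Big(\frac{a\log\Lambda}\Lambda\Big).
\end{equation*}
This shows that $\beta_\ell>0$. Since $\Gamma=\Lambda+O(1)$, it also gives the first formula in \eqref{law}. The second follows from $\Gamma'=\ell-1+\Pi_\ell/\beta$ and \eqref{Pi}.
\end{proof}

\section{Proof of Theorems \ref{TH1}, \ref{TH2} and \ref{TH3}}
We define the index to be the integer $\ell$ of Proposition \ref{propmode}. For $\ell\geq2$ the error in the differential equation \eqref{law} is integrable in $s$, and the rate will follow at once. For $\ell=1$ it is not, and we have to use all the modes in \eqref{match}. We treat this case first.

\begin{proposition}\label{propall}
If $\ell=1$, then \eqref{expansion} holds for every $m$, with universal constants $d_k$ and with $d_1=-1-\frac{\pi^2}3-\zeta(3)$.
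\end{proposition}
\begin{proof}
By \eqref{law}, $\Gamma\sim\sqrt{2s}$, $\Gamma'\to0$, and $W=\log(1/f)-1-\gamma\sim\Gamma$. Increasing $s_1$, we may assume that $\beta(s+\sigma)\leq Ce^{|\sigma|/4}\beta(s)$ whenever $s,s+\sigma\geq s_1$, and likewise for $f$. Fix an integer $m\geq4$.

\textbf{Step 1.} We derive a closed equation for $f$ and $\beta$. By \eqref{ode}, \eqref{Pi} and \eqref{beta0},
\begin{gather}
\beta'=-f+O(\beta^{3/2}),\qquad \beta_0=\int_0^\infty e^{-\sigma}f(s+\sigma)\,d\sigma+O(\beta^{3/2}),\label{b1}\\
\beta_j=-\int_0^{s-s_1}e^{-(j-1)\sigma}f(s-\sigma)\,d\sigma+O(\beta^{3/2})\quad\text{uniformly in }j\geq2 .\nonumber
\end{gather}
We insert these formulas into \eqref{match} with $\kappa=\Gamma(s)^{-m}$. The errors add up to $O(\beta^{3/2}/\kappa)=O(\beta\kappa)$. The sum over $j\geq2$ produces the kernel
\begin{equation*}
k_\kappa(\sigma)=\frac{(1-\kappa)^2}{e^\sigma-1+\kappa},\qquad \int_0^\infty k_\kappa\,d\sigma=(1-\kappa)\log\frac1\kappa .
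\end{equation*}
The range $\sigma>\sqrt\Gamma$ contributes $O(fe^{-\sqrt\Gamma/2})$ to the integrals. We thus obtain
\begin{equation}\label{closed}
fW=\beta+\cD f+O(f\,\Gamma^{1-m}),
\end{equation}
where
\begin{equation*}
\cD g(s)=\int_0^{\sqrt{\Gamma(s)}}\Big[e^{-\sigma}\big(g(s+\sigma)-g(s)\big)+k_\kappa(\sigma)\big(g(s)-g(s-\sigma)\big)\Big]d\sigma .
\end{equation*}

We need two properties of $\cD$. Let $I_s=[s-\sqrt\Gamma,s+\sqrt\Gamma]$. For any bounded $g$,
\begin{equation}\label{Drough}
|\cD g(s)|\leq C\log\Gamma\,\sup_{I_s}|g| .
\end{equation}
If $|g^{(k)}|\leq Cg(s)\Gamma^{-k}$ on $I_s$ for $k\leq m+1$, then Taylor's formula gives
\begin{equation}\label{Dsmooth}
\cD g(s)=\sum_{k=1}^mc_kg^{(k)}(s)+O\big(g(s)\Gamma^{-m}\big),\qquad c_k=1-(-1)^k\zeta(k+1).
\end{equation}
Here we used $\int_0^\infty\sigma^kk_\kappa\,d\sigma=k!\,\zeta(k+1)+O(\kappa\log\frac1\kappa)$ for $k\geq1$.

\textbf{Step 2.} We look for a formal solution of the form $\beta=f\,h(W)$. The relation $\beta'=-f$ then reads $W'=1/(h-h')(W)$, and \eqref{closed} becomes
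\begin{equation}\label{formal}
h(w)=w-\sum_{k\geq1}c_k\,e^{w}\Big(\frac1{h-h'}\frac{d}{dw}\Big)^ke^{-w}.
\end{equation}
Consider formal series $h=w+\sum_{i\geq1}h_iw^{-i}$. The $k$-th term of the sum is $O(w^{-k})$. Changing $h$ by $O(w^{-i})$ changes the right side by $O(w^{-i-2})$. Hence \eqref{formal} has a unique formal solution, whose first terms are
\begin{equation}\label{hfirst}
\begin{aligned}
h&=w+\frac{c_1}w+\frac{c_1-c_2}{w^2}+\cdots,\\
h-h'&=w-1+\frac{c_1}w+\frac{2c_1-c_2}{w^2}+\cdots .
\end{aligned}
\end{equation}
From now on, $h$ denotes this series truncated after the term $w^{-m}$. It satisfies \eqref{formal}, with the sum restricted to $k\leq m$, up to an error $O(w^{-m})$.

\textbf{Step 3.} For large $s$, define $\widetilde W(s)\to\infty$, $\tilde f(s)$ and $\eta(s)$ by
\begin{equation*}
\beta=\tilde f\,h(\widetilde W),\qquad \tilde f=e^{-\widetilde W-1-\gamma},\qquad f=(1+\eta)\tilde f .
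\end{equation*}
Then $\widetilde W\sim\Gamma$ and $\eta\to0$, by \eqref{law}. From \eqref{b1},
\begin{equation}\label{Wode}
(h-h')(\widetilde W)\,\widetilde W'=1+\eta+O(\Gamma^{-m}).
\end{equation}
We claim that $\eta=O(\Gamma^{-m})$. Suppose that $\eta=O(\Gamma^{-\nu})$ for some $\nu\in[0,m]$; this is true for $\nu=0$. Given $s$, let $V$ solve $(h-h')(V)V'=1$ with $V(s)=\widetilde W(s)$, and put $g=e^{-V-1-\gamma}$. By \eqref{Wode} and Gronwall's inequality, $\widetilde W-V=O(\Gamma^{-\nu-1/2})$ on $I_s$. Therefore $f-g=O(\tilde f(s)\Gamma^{-\nu})$ on $I_s$. The function $g$ satisfies the hypothesis of \eqref{Dsmooth}. By \eqref{Drough}, \eqref{Dsmooth} and Step 2, we get at time $s$
\begin{equation*}
\cD f=\tilde f\big(\widetilde W-h(\widetilde W)\big)+O(\tilde f\,\Gamma^{-\nu}\log\Gamma).
\end{equation*}
Now \eqref{closed} becomes
\begin{equation*}
fW-\tilde f\,\widetilde W=\tilde f\cdot O(\Gamma^{-\nu}\log\Gamma+\Gamma^{1-m}).
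\end{equation*}
Since $W=\widetilde W-\log(1+\eta)$, the left side equals $\tilde f\eta\,(\widetilde W+O(1))$. Thus $\eta=O(\Gamma^{-\nu-1/2}+\Gamma^{-m})$. The claim follows after $2m$ iterations.

\textbf{Step 4.} By \eqref{Wode}, $ds/d\widetilde W=(h-h')(\widetilde W)+O(\widetilde W^{1-m})$. We integrate this term by term and use $W=\widetilde W+O(W^{-m})$. In view of \eqref{hfirst}, the result is an expansion of the form \eqref{expansion} with remainder $O(W^{2-m})$. The coefficient of $\log W$ is $c_1=1+\frac{\pi^2}6$, and $d_1=c_2-2c_1=-1-\frac{\pi^2}3-\zeta(3)$. Since $m$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorems \ref{TH1} and \ref{TH2}]
The limit of the mass is given by Lemma \ref{lmmass}. If $\ell=1$, Proposition \ref{propall} gives \eqref{expansion}, and hence \eqref{explicit} and \eqref{stable}. If $\ell\geq2$, then \eqref{law} first gives $\Gamma=(\ell-1)s+O(\log s)$, and then
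\begin{equation*}
\Gamma=(\ell-1)s+\frac{\log s}{\ell-1}+\mathrm{const}+O\Big(\frac{\log s}s\Big).
\end{equation*}
Since $\lambda^2=4\tau f$, the first formula in \eqref{law} yields \eqref{rateell}.

By \eqref{profile} and $n(0,t)=1$, the function $n(\cdot,t)$ has at least $\ell$ sign changes for $t$ near $T$. For the original $L^1$ datum, $n$ is bounded and continuous down to the initial time. So Lemma \ref{lmsturm} with $z_0=\infty$ gives the stated bound on $\ell$.

It remains to prove that
\begin{equation}\label{sup}
\lambda^2\|u-U_\lambda\|_{L^\infty}\leq Ca^{1/3}.
\end{equation}
This also implies the last assertion of Theorem \ref{TH2}, because $a$ is exponentially small in $W$.

By \eqref{law}, the function $\bar p=\tau\beta/\Gamma$ is decreasing near $T$, and $p/\bar p\to1$. For a constant $c>0$, the function $c\bar p/(c\bar p+z)$ is therefore a subsolution of \eqref{neq}. By \eqref{point}, $n(\bar p(t),t)\to\frac12$. So, if $t_0$ is close to $T$ and $c$ is small, this subsolution lies below $n$ on the parabolic boundary of $\{z<\bar p(t),\ t>t_0\}$, and hence inside. Together with \eqref{basic}, this gives $|1-n|\leq C\min\{z/p,1\}$. Consequently $|\nabla v|\leq C/\lambda$.

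Fix $t$ near $T$ and rescale $u$ by $\lambda=\lambda(t)$. The function $\lambda^2u(\lambda x,t+\lambda^2t')$, for $-1\leq t'\leq0$, solves \eqref{KS} with bounded drift and bounded $L^1$ norm. Parabolic regularity bounds this function and its gradient at $t'=0$. Thus $|\nabla(u-U_\lambda)|\leq C\lambda^{-3}$.

Lemma \ref{lmpoint} gives the bound in \eqref{sup} at points where $|x|\geq a^{1/3}\lambda$ and $z\leq\delta\tau$. The gradient bound extends it to $|x|\leq a^{1/3}\lambda$. For $z\geq\delta\tau$, \eqref{basic} gives $\lambda^2(|u|+U_\lambda)\leq Cf\leq Ca$. This proves \eqref{sup}.
\end{proof}

Theorem \ref{TH3} will follow from the fact that the blow-up time is not differentiable at a solution of higher index.

\begin{proof}[Proof of Theorem \ref{TH3}]
Let $T(\alpha)$ be the maximal existence time and $n^\alpha$ the corresponding solution of \eqref{neq}. The data are bounded, so the solutions are bounded near $t=0$ and the comparison principle applies from $t=0$. It shows that $n^\alpha$ is non-increasing in $\alpha$. If $\tilde\alpha>\alpha$ and $T(\tilde\alpha)>T(\alpha)$, then $n^\alpha\geq n^{\tilde\alpha}\geq1-Cz$ up to time $T(\alpha)$, which contradicts Lemma \ref{lmmass}. So $T(\cdot)$ is non-increasing. By Lebesgue's theorem, it is differentiable almost everywhere on the set where it is finite. It therefore suffices to prove that, if $T=T(\alpha)<\infty$ and the index is at least two, then
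\begin{equation}\label{drop}
T(\alpha+\varepsilon)\leq T-c\,\varepsilon^{2/3}\qquad\text{for all small }\varepsilon>0 .
\end{equation}

Write $n=n^\alpha$, $\tilde n=n^{\alpha+\varepsilon}$ and $\tilde T=T(\alpha+\varepsilon)$. All constants below are independent of $\varepsilon$. For $t<\tilde T$, the function $E=\int_0^z(n-\tilde n)\,dz'$ satisfies
\begin{equation*}
E\geq0,\qquad E_z\geq0,\qquad \cQ E=E_z^2\geq0 .
\end{equation*}
At $t=0$ it equals $\varepsilon E_0$, where $E_0\geq0$ is a fixed function which is positive for large $z$.

Let $\delta_1=2^{-16}$. By Lemma \ref{lmmass}, there are $z_0>0$ and $t_0\in(0,T)$, with $T-t_0\leq z_0$, such that $n\leq\frac1{16}$ in the region
\begin{equation*}
\Omega=\{\delta_1\tau\leq z\leq z_0,\ t_0\leq t<T\}.
\end{equation*}
Take a large compact interval of $(0,\infty)$, and solve $\cQ w=0$ there up to time $T$, with zero boundary values and a non-trivial initial datum between $0$ and $E_0$. Then $E\geq\varepsilon w$. By the strong maximum principle, $E\geq c\varepsilon$ for $\delta_1(T-t_0)\leq z\leq z_0$ and $t_0\leq t<\tilde T$.

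The function $\chi=\tau^{1/4}z^{1/4}-\frac1{16}\tau^{1/2}$ is bounded in $\Omega$ and vanishes on $z=\delta_1\tau$. In $\Omega$ it satisfies
\begin{equation*}
\cQ\chi\leq\tau^{-1/2}\Big(\frac1{32}-\frac14y^{1/4}-\frac1{32}y^{-3/4}\Big)\leq0 .
\end{equation*}
Hence $E\geq c\varepsilon\chi$ in $\Omega\cap\{t<\tilde T\}$. In particular,
\begin{equation*}
E(\tau,t)\geq c\varepsilon\tau^{1/2}\qquad\text{for }t_0\leq t<\tilde T .
\end{equation*}

Let $t$ be close to $T$, and suppose that $\theta:=t+\tau/2\leq\tilde T$. Since $\ell\geq2$, \eqref{law} gives $a\leq C\tau$. So \eqref{match} with $\kappa=\frac12$ and the bound $f\log(1/f)\leq Ca$ yield $H(\theta,t)\leq C\tau^2$. Applying Lemma \ref{lmlaplace} to $\tilde n$, we find
\begin{equation*}
0<\int_0^\infty\tilde ne^{-2z/\tau}dz=H(\theta,t)-\int_0^\infty E_ze^{-2z/\tau}dz\leq C\tau^2-c\,\varepsilon\tau^{1/2}.
\end{equation*}
This is false for $\tau=c'\varepsilon^{2/3}$ if $c'>0$ is small. For this value of $\tau$ we must therefore have $\tilde T<T-\tau/2$. This proves \eqref{drop}, and with it the theorem.
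\end{proof}

\end{document}
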